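# The Gumbel law for planar Coulomb gases at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β > 0 and a general class of non-radial potentials, we find the exact asymptotics of all correlation functions of the planar Coulomb gas outside its droplet. They hold uniformly at all distances much larger than the particle spacing. It follows that the extreme particles form a Poisson process, that the spectral radius and the rightmost particle have Gumbel fluctuations, and that outlier probabilities have sharp asymptotics on every deviation scale. For the β-Ginibre ensemble this proves the Gumbel conjecture of Chafaï and Ferré.

## 1. Results

Fix β > 0 and let $(z_1,\dots,z_N)\in\mathbb C^N$ have density proportional to
$$\prod_{i<j}|z_i-z_j|^\beta\prod_i e^{-\beta NQ(z_i)/2}.$$
Let $\rho_k$ be its $k$-point correlation function with respect to Lebesgue measure. Write $U^\alpha(z)=\int\log|z-y|\,d\alpha(y)$ and $q=\Delta Q/4$.

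The equilibrium measure is $\sigma_Q=\pi^{-1}q1_S\,dz$, where $S$ is the droplet. The effective potential $\zeta_Q=Q/2-U^{\sigma_Q}-\text{const}$ is nonnegative and vanishes on $S$.

**Assumptions.**

- $Q$ is continuous, and $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$.
- $Q$ is $C^\infty$ near $S$, $q>0$ on $S$, and $\zeta_Q>0$ off $S$.
- $S$ is the closure of a connected domain bounded by finitely many disjoint $C^\infty$ Jordan curves.

### Previous results

For β = 2, the Gumbel law for the spectral radius is due to Rider [R] for $Q=|z|^2$ and to Chafaï and Péché [CP] for radial $Q$. For the rightmost particle see [B, CESX]. Ma and Meng [MM] obtained rates and sharp deviation asymptotics for radial $Q$. Kernel asymptotics for non-radial $Q$ are in [HW, AC]. All these works use the determinantal structure.

For general β, Chafaï and Ferré [CF] conjectured the Gumbel law on the basis of simulations. Can, Forrester, Téllez and Wiegmann [CFTW] predicted the exterior density for $Q=|z|^2$ heuristically.

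To my knowledge, the best rigorous results at fixed β ≠ 2 are upper bounds. Ameur [A] confined the gas to distance $O(\sqrt{\log N/N})$ from $S$. Thoma [T] proved $\rho_1\le CNe^{-\beta N\zeta_Q}$. He noted that this misses the $\log\log N$ term of the spectral radius, and asked for lower bounds.

### New results

For $w\notin S$, consider the component of $\hat{\mathbb C}\setminus S$ containing $w$. Let $\omega_w$ be its harmonic measure and $G(\cdot,w)$ its Green function, extended by zero. Define the conformal radius by $G(z,w)=\log(\operatorname{rad}(w)/|z-w|)+o(1)$ as $z\to w$. Put
$$Z_N=\frac1{N!}\int\prod_{i<j}|z_i-z_j|^\beta e^{-\frac\beta2\sum|z_i|^2}dz,\qquad f_\beta=\lim_{N\to\infty}\frac{\frac\beta4N^2\log N-\frac{3\beta}8N^2-\log Z_N}{N}.$$
This is the bulk free energy per particle. Its existence is known, and also follows from our proof. One has $e^{f_2}=(2\pi^3)^{-1/2}$. Define
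$$I_N(w)=e^{f_\beta}\big(Ne^{\omega_w(\log q)}\big)^{1-\beta/4}\operatorname{rad}(w)^{-\beta/2}e^{-\beta N\zeta_Q(w)}.$$

**Theorem 1.** For every β > 0 and $k\ge1$ there is $s_0=s_0(k,\beta,Q)$ such that, whenever $s:=\sqrt N\min(1,\min_a\operatorname{dist}(w_a,S))\ge s_0$,
$$\rho_k(w_1,\dots,w_k)=\prod_aI_N(w_a)\prod_{a<b}e^{-\beta G(w_a,w_b)}\,\big(1+O(s^{-1/16})+o(1)\big).$$
Both errors are uniform in $w_1,\dots,w_k$, and $o(1)$ refers to $N\to\infty$.

**Theorem 2.** Let $E_N$ be Borel sets with $\sqrt N\operatorname{dist}(E_N,S)\to\infty$ and $\int_{E_N}I_N\to\Lambda<\infty$. Then the number of particles in $E_N$ converges in law to Poisson(Λ). The limits for finitely many disjoint such sets are independent. If Λ = 0, then
$$\mathbb P(\text{some }z_j\in E_N)=(1+o(1))\int_{E_N}I_N.$$

Set
$$c_\beta=e^{f_\beta}2^{-1-\beta/2}\beta^{\beta/4-1/2},\qquad a_N=\tfrac12\log N-\tfrac{2+\beta}4\log\big(\tfrac12\log N\big).$$
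Let $\mathcal G$ have distribution function $e^{-e^{-x}}$.

**Theorem 3.** For every β > 0 the following hold.

(a) Let $\hat z$ denote a nearest point of $S$ to $z$. The points
$$\big(\hat z_j,\ \beta Nq(\hat z_j)|z_j-\hat z_j|^2-a_N\big),\qquad z_j\notin S,$$
converge to a Poisson process on $\partial S\times(-\infty,\infty]$ with intensity $c_\beta\sqrt{q(z)}\,|dz|\,e^{-x}dx$.

(b) If $Q$ is radial and $S$ has outer radius $t_0$, then
$$\beta Nq(t_0)\big(\max_j|z_j|-t_0\big)_+^2-a_N-\log\big(2\pi t_0c_\beta\sqrt{q(t_0)}\big)\Rightarrow\mathcal G.$$
The analogous statement holds for $\min_j|z_j|$ at the inner edge of an annulus.

(c) If $S$ has a unique rightmost point $z_*$, and $\partial S$ has curvature $\kappa>0$ there, then
$$\beta Nq(z_*)\big(\max_j\operatorname{Re}z_j-\operatorname{Re}z_*\big)_+^2-b_N\Rightarrow\mathcal G,$$
where
$$b_N=\tfrac14\log N-\tfrac{3+\beta}4\log\big(\tfrac14\log N\big)+\log\big(c_\beta(\pi/\kappa)^{1/2}(q(z_*)/\beta)^{1/4}\big).$$

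At β = 2 these formulas agree with [R, AC, MM]. We do not obtain Berry–Esseen rates, and our assumptions exclude some degenerate radial potentials allowed in [MM].

### Method

Ward identities were used for planar gases in [AHM, LS, BBNY]. Applying them at the edge requires three further ingredients.

1. **A local law up to the boundary** (§3). The local laws of [AS] hold away from the boundary. Ours combines Ameur's resampling identity [A] and Thoma's density bound [T] with a minimum principle.
2. **Control of the anisotropy term** identified in [LS, BBNY] (§5). We cut out a random ellipse and map it to itself, preserving area. Averaging over the centre is in the spirit of Kendall's treatment of the circle problem.
3. **Convergence of the chemical potential** (§8). We exchange a disc between two independent gases.

The proofs use only classical potential theory and elliptic regularity.

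## 2. Microscopic set-up

Translate so that $0\in\operatorname{int}S$. In §§2–8 we dilate by $R=\sqrt{Nq(0)/\pi}$ and put
$$\Sigma=RS,\quad m_N(z)=\frac{q(z/R)}{q(0)},\quad\mu_N=m_N1_\Sigma\,dz,\quad\zeta(z)=N\zeta_Q(z/R),\quad d(z)=\operatorname{dist}(z,\Sigma).$$
Thus $\mu_N$ has mass $N$ and $m_N(0)=1$. In these sections $G$, $\omega_w$ and rad refer to Σ. Write $\langle z\rangle=2+|z|$, and let $\mathbf n$ be the outer normal of Σ.

The function ζ is $C^1$ across ∂Σ. On the outer side it is smooth up to the boundary, with $\Delta\zeta=2\pi m_N$. So for $z=\hat z+d\,\mathbf n$ with $0\le d\le cR$,
$$\zeta=\pi m_N(\hat z)d^2+O(d^3/R),\qquad\nabla\zeta=2\pi m_N(\hat z)\,d\,\mathbf n+O(d^2/R).\tag{2.1}$$
Together with the assumptions this gives, everywhere,
$$\zeta\ge cR^2\log(1+d^2/R^2).\tag{2.2}$$
Hence $e^{-\beta\zeta}\le C_A\langle d\rangle^{-A}$ for any fixed $A$ and all large $N$.

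For signed measures put
$$[\alpha,\alpha']=-\iint_{x\ne y}\log|x-y|\,d\alpha(x)\,d\alpha'(y),\qquad F(\alpha)=\tfrac12[\alpha,\alpha].$$

A **gas** is specified by a background $\mu=m1_\Sigma\,dz$ with $c_0\le m\le1/c_0$, and a function
$$\lambda=\sum_{a=1}^kt_a\log|\cdot-w_a|,\qquad t_a\in[0,1],\ w_a\in\mathbb C,$$
such that $n=\mu(\mathbb C)-\sum t_a$ is an integer. It has $n$ particles, with density proportional to $e^{-\beta H}$, where
$$H=F(\nu)+X(\zeta-\lambda),\qquad X=\sum_j\delta_{z_j},\qquad\nu=X-\mu.$$
The original model is the gas with $\mu=\mu_N$ and $\lambda=0$. When $\lambda=0$ we write $Z(\mu)=\frac1{n!}\int e^{-\beta H}$.

Throughout, $N$ is large and $\|\cdot\|_p$ is the $L^p(\mathbb P)$ norm. Constants may depend on $\beta,Q,c_0,k,p$, but not otherwise on the gas.

## 3. A local law up to the edge

Let $\bar f(z)$ denote the average of $f$ over $B(z,1)$. Put
$$u_j=\sum_{i\ne j}\log|\cdot-z_i|-U^\mu+\lambda.$$
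Given the other particles, $z_j$ has density proportional to $e^{\beta(u_j-\zeta)}$. Since $\Delta u_j\ge-C$,
$$u_j\le\bar u_j+C,\qquad e^{\beta u_j(z)}\le C\int_{B(z,1)}e^{\beta u_j}.\tag{3.1}$$
Define
$$\varphi(z)=e^{\beta\zeta(z)}\rho_1(z)=n\,\mathbb E\Big[e^{\beta u_1(z)}\Big/\int e^{\beta(u_1-\zeta)}\Big].$$
Integrating first over $z_j$ gives the resampling identity: for $f\ge0$,
$$\mathbb E\sum_j\int f(z_j,z)e^{\beta(u_j(z)-u_j(z_j))}dz=\iint f(y,z)e^{-\beta\zeta(y)}\varphi(z)\,dy\,dz.\tag{3.2}$$

The first lemma is essentially Thoma's [T]. We include a proof because we need it with λ.

**Lemma 1.** We have $\rho_l(x_1,\dots,x_l)\le C_l\prod_ie^{-\beta\zeta(x_i)}$. For every unit disc $B$ and $p\ge1$, we have $\mathbb EX(B)^p\le C_p\int_Be^{-\beta\zeta}$.

*Proof.* The function $u_1$ is subharmonic off Σ and tends to $-\infty$ at infinity. By (3.1) on Σ and the maximum principle, $e^{\beta u_1}\le C\int e^{\beta(u_1-\zeta)}$ everywhere. So φ is continuous, subharmonic off Σ, and vanishes at infinity. It attains its maximum $K$ at some $x_0\in\Sigma$, and (3.1) gives $K\le C\,\mathbb EX(B(x_0,1))$.

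Let $z_j\in B$. Averaging $u_j$ over the annulus $8<|z-z_j|<9$ gains at least $\log4$ from each other particle in $B$. So this average is at least $u_j(z_j)+X(B)\log4-C$. Jensen's inequality and (3.2) give
$$\mathbb E\big[X(B)4^{\beta X(B)}\big]\le CK\int_Be^{-\beta\zeta}.$$
Take $B=B(x_0,1)$ and $a=\mathbb EX(B)$. Convexity gives $a4^{\beta a}\le Ca$, so $a$ and $K$ are bounded.

This proves the moment bound and the case $l=1$. Conditioning on a particle gives a gas with one more term in λ, so general $l$ follows by induction. ∎

**Lemma 2 (local law).** Let $U=U^\nu$. For all $x,z\in\mathbb C$ and $p<\infty$,
$$\|\bar U(x)-\bar U(z)\|_p\lesssim\log\langle x-z\rangle+\log\langle d(x)\rangle.\tag{3.3}$$
If $f\in C^2$ is supported in any disc of radius $r\ge1$, then
$$\|\nu(f)\|_p\lesssim r^2\sup|\nabla^2f|\,\log(2r).\tag{3.4}$$

*Proof.* Define
$$Y_x=\sum_j\langle z_j-x\rangle^{-3}\int_{B(x,1)\cup B(z_j,3)}e^{\beta(u_j(z)-u_j(z_j))}dz.$$
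By (3.2) and Lemma 1, $\mathbb EY_x\le C$. So $y_x=\log(2+Y_x)$ has bounded moments of all orders. Put $b_j=y_x+\log\langle z_j-x\rangle$. Jensen's inequality and (3.1) give
$$\bar u_j(x)\le u_j(z_j)+Cb_j,\qquad u_j\le u_j(z_j)+C_1b_j\ \text{ on }B(z_j,2).$$

The nonnegative function $u_j(z_j)+C_1b_j-u_j$ has average $O(b_j)$ on $B(z_j,2)$, because $\Delta u_j\ge-C$. It therefore has average $O(b_j)$ on every unit disc inside $B(z_j,2)$. Thus
$$\bar u_j(z)\ge\bar u_j(x)-Cb_j\qquad\text{for }|z-z_j|\le1.$$
The average of $\log|\cdot-w|$ over $B(z,1)$ is $\log\langle z-w\rangle+O(1)$. Hence there is a constant $A$ such that
$$\bar U(z)\ge\bar U(x)-A\big(y_x+\log\langle z-x\rangle\big)\quad\text{on }\mathcal D=\bigcup_j\overline{B(z_j,1)}.\tag{3.5}$$

Let $x'$ be a nearest point of Σ to $x$. Let $\mu'$ be the restriction of μ to $B(x',r_0)$, where the constant $r_0$ is chosen so that its mass $M$ exceeds $A+k$. Then
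$$W:=\bar U+\bar U^{\mu'}=\bar U+M\log\langle\cdot-x'\rangle+O(1)$$
is superharmonic off $\mathcal D$ and tends to $+\infty$ at infinity. By (3.5),
$$W\ge\bar U(x)-Ay_x-A\log\langle d(x)\rangle-C\quad\text{on }\mathcal D.$$
The minimum principle extends this bound to the whole plane. So for all $z$,
$$\bar U(x)-\bar U(z)\le C\big(y_x+\log\langle z-x\rangle+\log\langle d(x)\rangle\big).$$
Exchanging $x$ and $z$ proves (3.3).

Now let $f$ be supported in $B(x,r)$. If $d(x)\ge2r$, then (3.4) follows from Lemma 1 and (2.2). Otherwise write
$$\nu(f)=\frac1{2\pi}\int\Delta f\,\big(\bar U-\bar U(x)\big)+\nu(f-\bar f).$$
Apply (3.3) to the first term. For the second use $|f-\bar f|\lesssim\sup|\nabla^2f|$ and Lemma 1. ∎

## 4. Quadratic statistics and random cuts

Fix a smooth radial cutoff Ξ, equal to 1 on $B(0,1)$ and supported in $B(0,2)$. Write $\Xi_\ell=\Xi(\cdot/\ell)$, and
$$\mathcal B(K)=\iint_{x\ne y}K(x,y)\,d\nu(x)\,d\nu(y).$$
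The estimates below use only (3.4) and the moment bounds for $|\nu|$ on unit discs. So they also hold when ν is a difference of two such measures. Derivative bounds on kernels are required up to total order 10.

Suppose $K$ is supported in a product of discs of radii $r,r'\ge1$, and $|\nabla_x^a\nabla_y^bK|\le hr^{-a}r'^{-b}$. Then
$$\mathbb E\Big|\iint K\,d\nu\,d\nu\Big|\lesssim h\log(2r)\log(2r'),\tag{4.1}$$
with the diagonal included. To see this, expand $K$ in a Fourier series on a larger box and multiply by cutoffs in $x$ and $y$. Then apply Cauchy–Schwarz and (3.4) to each term. The coefficient of index $l\in\mathbb Z^4$ is $O(h\langle l\rangle^{-10})$, while (3.4) costs only $\langle l\rangle^4$.

**Lemma 3.** Let $K$ vanish unless $x$ lies in a given disc of radius $O(L)$, where $L\ge1$. Suppose $|K|\le h(1)$ for $|x-y|\le2$. Suppose also that, for $r=2,4,8,\dots$,
$$|\nabla_x^a\nabla_y^bK|\le h(r)\min(r,L)^{-a}r^{-b}\quad\text{when }r/2\le|x-y|\le2r.$$
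Then
$$\mathbb E|\mathcal B(K)|\lesssim\sum_{r=1,2,4,\dots}h(r)\,(1+L^2/r^2)\log^2(2r).$$

*Proof.* Decompose dyadically in $x-y$. Split the piece at scale $r$ into $O(1+L^2/r^2)$ pieces by a partition of unity in $x$. Use (4.1) for $r\ge2$, and Lemma 1 for $r=1$. ∎

We record three further estimates. In each, $\ell\ge2$.

**Negligible kernels.** Call $K_0$ *negligible* if it vanishes for $|x|>5$ and, with $\varrho=|x-y|$,
$$|\nabla_x^a\nabla_y^bK_0|\lesssim\varrho^{1/2-a-b}\quad(\varrho\le1),\qquad|\nabla_x^a\nabla_y^bK_0|\lesssim\varrho^{-1-b}\quad(\varrho\ge1).$$
For such a kernel, Lemma 3 gives
$$\mathbb E\big|\mathcal B\big(K_0(\tfrac{x-x_0}\ell,\tfrac{y-x_0}\ell)\big)\big|\lesssim\ell^{3/2}.\tag{4.2}$$

**Angular kernels.** For γ smooth off 0 and homogeneous of degree 0, put
$$\mathcal T_\ell(f,\gamma)=\mathcal B\big(f(x)\gamma(x-y)\Xi_\ell(x-y)\big).$$
If $f$ is supported in a disc of radius $O(L)$, with $L\ge\ell$ and $|\nabla^af|\le hL^{-a}$, then Lemma 3 gives
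$$\mathbb E|\mathcal T_\ell(f,\gamma)|\lesssim hL^2\|\gamma\|_{C^{10}(S^1)}.\tag{4.3}$$

**Neutral perturbations.** Let $e$ be a deterministic signed measure of total mass zero on $B(x_0,5\ell)$. Outside $B(x_0,10\ell)$ we have $|\nabla^aU^e(y)|\lesssim|e|(\mathbb C)\,\ell\,|y-x_0|^{-1-a}$. A dyadic decomposition and (3.4) give
$$\big\|\nu\big((1-\Xi_{10\ell}(\cdot-x_0))U^e\big)\big\|_p\lesssim|e|(\mathbb C)\log\ell.\tag{4.4}$$
Suppose further that $e$ has density bounded by $\varepsilon\le1$, so that $|U^e|\lesssim\varepsilon\ell^2$. Let $\nu'$ agree with ν outside $B(x_0,5\ell)$ and satisfy $\||\nu'|(B(x_0,20\ell))\|_2\lesssim\ell^2$. Since $F(\nu'+e)-F(\nu')=F(e)-\nu'(U^e)$, we get
$$\|F(\nu'+e)-F(\nu')\|_2\lesssim\varepsilon\ell^4.\tag{4.5}$$

### A random disc

Let $D=\{z:|z-c|^2<\mathsf s\}$, with $c$ and $\mathsf s$ independent of each other and of the gas. The centre $c$ has a smooth density $\mathsf a$ supported in $B(0,1)$. The variable $\mathsf s\in[4,9]$ has a smooth distribution function Ψ. Thus $B(0,1)\subset D\subset B(0,4)$.

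For $T\in SL_2(\mathbb R)$ near the identity, put $g_T(u)=-\log|Tu|$ and
$$P_0(x)=\mathbb P(x\in D),\qquad P_1(x,y)=\mathbb P(x\in D,\ y\notin D),$$
$$K_T(x,y)=\mathbb E\Big[1_{x\in D,\,y\notin D}\big(g_T(c+i(x-c)-y)-g_T(x-y)\big)\Big].$$
The function $P_0$ is smooth, and $P_1(x,y)=P_0(x)$ for $|y|\ge4$.

**Lemma 4.** Write $y-x=\varrho v$ with $|v|=1$. For $x,y$ in a bounded set,
$$P_1=\varrho A_0,\qquad K_T=\varrho(A_1+A_0\log\varrho),$$
where $A_0,A_1$ are smooth in $(x,\varrho,v)$ up to $\varrho=0$, uniformly in $T$. Moreover, $K_T$ is negligible.

*Proof.* Substitute $c=x+\frac{1+i}2\varrho v+vu$, with $u\in\mathbb C$. Then
$$c+i(x-c)-y=(1-i)vu,\qquad|y-c|^2-|x-c|^2=-2\varrho\operatorname{Re}u.$$
Therefore
$$K_T=\int_{\operatorname{Re}u<0}\mathsf a(c)\big[\Psi(|y-c|^2)-\Psi(|x-c|^2)\big]\big(g_T((1-i)vu)-g_T(v)+\log\varrho\big)\,du.$$
The kernel $P_1$ is the same integral without the last factor.

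The square bracket is ϱ times a smooth function, and $u$ ranges over a bounded set. The only unbounded term in $u$ is $-\log|u|$, which is integrable and independent of the parameters. Differentiating under the integral proves the representation.

A derivative in $x$ or $y$ costs at most $C/\varrho$, which gives the required bounds near the diagonal. For large $|y|$ the condition $y\notin D$ is automatic. The required decay then follows by expanding the difference of logarithms. ∎

## 5. Isotropy

For a symmetric traceless matrix $A$, put $\gamma_A(u)=Au\cdot u/|u|^2$.

**Lemma 5.** Suppose $B(x_0,5\ell)\subset\Sigma$, and $|\nabla m|+|\nabla\lambda|\lesssim\ell^{-4}$ on this disc. Then, for $|A|\le1$,
$$\big|\mathbb E\,\mathcal T_\ell\big(P_0(\tfrac{\cdot-x_0}\ell),\gamma_A\big)\big|\lesssim\ell^{7/4}.$$

*Proof.* Take coordinates with $x_0=0$. By (4.3) we may assume that ℓ is large. Let $\varepsilon=\pm\ell^{-1/4}$ and $T=e^{-\varepsilon A/2}$, and let $\mathsf J$ be rotation by $\pi/2$. Since $A\mathsf J=-\mathsf JA$,
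$$M:=T\mathsf JT^{-1}=\mathsf Je^{\varepsilon A}.$$
Define $\Phi(x)=\ell Tc+M(x-\ell Tc)$ on the ellipse $\ell TD$, and $\Phi(x)=x$ elsewhere. This is an area-preserving bijection of the plane. For each $D$, a change of variables gives $\mathbb Ee^{-\beta(H(\Phi_\#X)-H(X))}=1$. By Jensen's inequality,
$$\mathbb E[H(\Phi_\#X)-H(X)]\ge0.$$

The term $X(\zeta)$ is unchanged by Φ, and $X(\lambda)$ changes by $O(\ell^{-1})$ in mean. The measure $\Phi_\#\mu-\mu$ is neutral, with density $O(\ell^{-3})$. So (4.5) gives
$$\mathbb E[F(\Phi_\#\nu)-F(\nu)]\ge-C\ell.\tag{5.1}$$

Now average over $D$. Put $\tilde x=T^{-1}x/\ell$ and $\gamma^\varepsilon(u)=-\log(|e^{\varepsilon A}u|/|u|)$. The left side of (5.1) becomes $\mathbb E\mathcal B(K)$, where
$$K(x,y)=\tfrac12\big(P_0(\tilde x)-P_1(\tilde x,\tilde y)\big)\gamma^\varepsilon(x-y)+K_T(\tilde x,\tilde y).$$
The first term accounts for pairs inside the ellipse, and the second for pairs separated by its boundary.

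By Lemma 4, $K$ differs from $\frac12P_0(\tilde x)\gamma^\varepsilon(x-y)\Xi_\ell(x-y)$ by a rescaled negligible kernel. Also, in $C^{10}$,
$$\gamma^\varepsilon=-\varepsilon\gamma_A+O(\varepsilon^2),\qquad P_0\circ T^{-1}=P_0+O(|\varepsilon|).$$
So (4.2), (4.3) and (5.1) give
$$\varepsilon\,\mathbb E\mathcal T_\ell(P_0(\cdot/\ell),\gamma_A)\le C(\ell^{3/2}+\varepsilon^2\ell^2).$$
Use both signs of ε. ∎

## 6. The Ward identity at the edge

Consider a scale function
$$L(x)=\min\big(R,\ \min_a(d_a+|x-x_a|)\big),$$
with a bounded number of centres $x_a$. Suppose $L\ge s$, where $s$ exceeds a large constant. Suppose that each singularity $w_a$ of λ is a centre, with $d_a=d(w_a)$. Then
$$2|z-w_a|\ge L(z)-d(z).\tag{6.1}$$
From now on, $\theta=1-\beta/4$.

**Proposition 6.** Let $\psi\in C^{20}$ be a vector field supported in $\{d\le cR\}$. Assume that, for $a\le20$, we have $|\nabla^a\psi|\lesssim L^{-1-a}$ everywhere and $|\nabla^am|\lesssim L^{-a}$ on Σ. Let σ be the signed measure $\operatorname{div}(\psi\mu)$, including its part on ∂Σ. Then
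$$\mathbb E\big[\nu(U^\sigma)+X(\psi\cdot\nabla\zeta)\big]=\frac\theta\beta\big(\sigma(\log m)-\sigma(\partial\Sigma)\big)-\sigma(\lambda)+O(s^{-1/16}).$$

*Proof.* Put
$$k_\psi(x,y)=\frac{(\psi(x)-\psi(y))\cdot(x-y)}{|x-y|^2}.$$
Then $\int k_\psi(\cdot,y)\,d\mu(y)=\psi\cdot\nabla U^\mu-U^\sigma$. Expanding $X=\mu+\nu$ gives
$$\sum_j\psi(z_j)\cdot\nabla_jH=-\tfrac12\mathcal B(k_\psi)+\nu(U^\sigma)+X\big(\psi\cdot\nabla(\zeta-\lambda)\big).$$
Integration by parts therefore yields
$$\mathbb E\big[\nu(U^\sigma)+X(\psi\cdot\nabla\zeta)\big]=\mathbb E\Big[\tfrac1\beta X(\operatorname{div}\psi)+\tfrac12\mathcal B(k_\psi)+X(\psi\cdot\nabla\lambda)\Big].\tag{6.2}$$
We also have
$$\mu(\operatorname{div}\psi)=\sigma(\log m)-\sigma(\partial\Sigma),\qquad\mu(\psi\cdot\nabla\lambda)=-\sigma(\lambda).$$
So we must show that the right side of (6.2) equals $(\frac1\beta-\frac14)\mu(\operatorname{div}\psi)+\mu(\psi\cdot\nabla\lambda)+O(s^{-1/16})$.

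These expressions are linear in ψ. Take a partition of unity on discs $B(y_i,L(y_i)/100)$. Only $O(1)$ discs occur at each dyadic scale. It thus suffices to treat one piece, with $L=L(y_i)$ now a number, and obtain the error $O(L^{-1/16})$.

*Linear terms.* By (3.4), $\mathbb E|\nu(\operatorname{div}\psi)|\lesssim L^{-1}$. The same bound holds for $\nu(\psi\cdot\nabla\lambda)$. If $d(y_i)\le L/10$, this follows from (6.1) and (3.4). Otherwise it follows from Lemma 1 and (2.2).

*Quadratic term.* Put $\ell=L^{1/4}$ and $u=(x-y)/|x-y|$. Consider the kernel
$$k_\psi(x,y)-\big(\nabla\psi(x)u\cdot u\big)\,\Xi_\ell(x-y).$$
After multiplication by $\Xi_L(x-y_i)$, it satisfies Lemma 3 with
$$h(r)\lesssim\begin{cases}rL^{-3},&r\le\ell/2,\\ L^{-2},&\ell/2<r\le L,\\ (Lr)^{-1},&r>L.\end{cases}$$
The remaining part is supported where $y\in\operatorname{supp}\psi$ and $|x-y|\gtrsim L$. It satisfies the last bound with $x$ and $y$ exchanged. So this kernel contributes $O(\ell^{-1})$.

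Next write
$$\nabla\psi\,u\cdot u=\tfrac12\operatorname{div}\psi+f_1\gamma_{A_1}(u)+f_2\gamma_{A_2}(u),$$
with $A_1,A_2$ a basis of the symmetric traceless matrices. The kernel $\frac12\operatorname{div}\psi(x)\Xi_\ell(x-y)$ is smooth. Splitting it into $O(L^2/\ell^2)$ pieces and using (4.1), its full double integral is $O(\ell^{-2}\log^2\ell)$ in mean. Removing the diagonal leaves the contribution $-\frac12X(\operatorname{div}\psi)$ to $\mathcal B(k_\psi)$. This gives the coefficient $-\frac14$.

It remains to bound $\mathbb E\mathcal T_\ell(f,\gamma_A)$ for $f=f_1,f_2$. Let $P=P_0(\cdot/\ell)/(\ell^2\int P_0)$. By (4.3), replacing $f$ by $f*P$ costs $O(\ell/L)$. We are left with
$$\int f(x_0)\,\mathbb E\mathcal T_\ell\big(P(\cdot-x_0),\gamma_A\big)\,dx_0,\qquad\int|f|\lesssim1.$$
If $\operatorname{dist}(x_0,\partial\Sigma)>20\ell$, the expectation is $O(\ell^{-1/4})$. Inside Σ this is Lemma 5, which applies by (6.1). Outside Σ it follows from Lemma 1 and (2.2). For the remaining $x_0$ the expectation is $O(1)$ by (4.3), and these points carry $\int|f|\lesssim\ell/L$.

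The total error is $O(\ell^{-1/4})=O(L^{-1/16})$. ∎

## 7. Correlation functions up to a constant

Fix a smooth radial probability density χ supported in $B(0,1)$, and let $\chi_r=r^{-2}\chi(\cdot/r)$. Put $\chi_*=\chi_{\varepsilon_0R}$, where $B(0,2\varepsilon_0)\subset S$. For $j\in\mathbb Z$ define
$$\mu^j=\mu_N+j\chi_*,\qquad\Lambda_j=\log Z(\mu^j)+j\theta\,\chi_*(\log m_N),$$
and put
$$\mathcal I(w)=e^{\theta\omega_w(\log m_N)}\operatorname{rad}(w)^{-\beta/2}e^{-\beta\zeta(w)}.$$

**Proposition 7.** Fix $j$ and $k$, and suppose $s=\min(R,\min_ad(w_a))$ exceeds a large constant. The gas with background $\mu^j$ and $\lambda=0$ satisfies
$$\rho_k(w_1,\dots,w_k)=e^{\Lambda_{j-k}-\Lambda_j-k\theta+O(s^{-1/16})}\prod_a\mathcal I(w_a)\prod_{a<b}e^{-\beta G(w_a,w_b)}.$$

*Proof.* **Step 1: a vector field.** Let $w$ be one of the points, and put $L_w(z)=\min(R,d(w)+|z-w|)$. We construct $v_w$ on Σ with
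$$\operatorname{div}(v_w1_\Sigma)=\omega_w-\chi_*,\qquad|\nabla^av_w|\lesssim L_w^{-1-a}.\tag{7.1}$$

Let Ω be the complementary component containing $w$. Let $\phi:\Omega\to\mathbb D$ be the dilate of a fixed conformal map, and put $o=\phi^{-1}(0)$. The map extends to a smooth diffeomorphism of the closures. So for $z\in\overline\Omega$ with $d(z)\le cR$,
$$|\phi(z)-\phi(w)|\gtrsim\min(|z-w|,R)/R.\tag{7.2}$$

For $z\in\Sigma$ at distance $t\le cR$ from its nearest point $\hat z\in\partial\Omega$, set
$$h(z)=\operatorname{Im}\log\big(1-e^{-t/R}\phi(\hat z)\overline{\phi(w)}\big),$$
and cut this off smoothly in $t/R$. The argument of the logarithm has modulus at least a constant times
$$t/R+|\phi(\hat z)-\phi(w)|\gtrsim L_w(z)/R.$$
Hence $|\nabla^ah|\lesssim L_w^{-a}$.

By the formula for the Poisson kernel, $d\omega_w-d\omega_o=-\pi^{-1}dh$ along ∂Ω. So, for the appropriate sign, $\pm\pi^{-1}1_\Sigma\nabla^\perp h$ has divergence $\omega_w-\omega_o$. Add to it the gradient of a solution of the Neumann problem
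$$\Delta y=-\chi_*\ \text{ in }\Sigma,\qquad\partial_{\mathbf n}y=-d\omega_o/|dz|\ \text{ on }\partial\Sigma.$$
This problem is solvable because Σ is connected, and $y$ is the dilate of a fixed smooth function. This proves (7.1).

Let $m$ be the density of $\mu_N+b\chi_*$, for any bounded $b$, and put $\psi_w=v_w/m$ on Σ. Extend it by the reflection
$$\psi_w(\hat z+d\,\mathbf n)=\sum_{i=1}^{21}a_i\,\psi_w(\hat z-i\,d\,\mathbf n),\qquad\sum_ia_i(-i)^l=1\quad(0\le l\le20),$$
and cut off in $d/R$. Each reflected point $z'$ has $|z'-w|\ge d$, so $L_w(z')\gtrsim L_w(z)$. Thus $|\nabla^a\psi_w|\lesssim L_w^{-1-a}$ everywhere, for $a\le20$.

**Step 2: matching outside the droplet.** We claim that
$$\int\big|G(\cdot,w)+\psi_w\cdot\nabla\zeta\big|\,e^{-\beta\zeta}\lesssim1/s.\tag{7.3}$$
The integrand vanishes on Σ. On ∂Σ we have
$$\partial_{\mathbf n}G=2\pi\,d\omega_w/|dz|=-2\pi\,v_w\cdot\mathbf n.$$

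First consider the exterior region $d\le cL_w$. In Ω,
$$G(z,w)=\log\big|1-\phi(z)\overline{\phi(w)}\big|-\log|\phi(z)-\phi(w)|,$$
so (7.2) gives $|\nabla^2G|\lesssim L_w^{-2}$ in this region. By (2.1) the first-order terms cancel, and $|G+\psi_w\cdot\nabla\zeta|\lesssim d^2/L_w^2$. The region contributes at most $C\int_{\partial\Sigma}L_w^{-2}|dz|\lesssim1/s$.

For the region $d>cL_w$, use the identity
$$U^{\delta_w}-U^{\omega_w}=\text{const}-G(\cdot,w).\tag{7.4}$$
Compare its values at $z$ and at $\hat z$. Since $\omega_w$ has bounded density, this gives $G(z,w)\le C\log\langle d(z)\rangle+\log^+(1/|z-w|)$. Also $|\psi_w\cdot\nabla\zeta|\lesssim d$. By (2.2), this region also contributes $O(1/s)$.

**Step 3: interpolation.** We may assume that the $w_a$ are distinct. Put
$$\tau=\sum_a\delta_{w_a}-k\chi_*,\qquad\sigma=\sum_a\omega_{w_a}-k\chi_*,\qquad\nu_0=X-\mu^{j-k}.$$
Let $\mathbb E_t$ refer to the gas with background $\mu^{j-k}+tk\chi_*$ and $\lambda=t\sum_a\log|\cdot-w_a|$. This is the tilt of $\mathbb E_0$ by $e^{\beta t\nu_0(U^\tau)}$. Since $F(\nu_0+\tau)=F(\nu_0)-\nu_0(U^\tau)+F(\tau)$,
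$$\rho_k=\frac{Z(\mu^{j-k})}{Z(\mu^j)}\exp\Big(-\beta\sum_a\zeta(w_a)-\beta F(\tau)+\beta\int_0^1\mathbb E_t\,\nu_0(U^\tau)\,dt\Big).\tag{7.5}$$

The measure $\nu_0$ has total mass zero, so (7.4) gives
$$\nu_0(U^\tau)=\nu_0(U^\sigma)-\sum_aX(G(\cdot,w_a)).$$
Take $\psi=\sum_a\psi_{w_a}$, built with the background of $\mathbb E_t$. By (7.3) and Lemma 1, we may replace $-\sum_aX(G(\cdot,w_a))$ by $X(\psi\cdot\nabla\zeta)$, with mean error $O(1/s)$. Under $\mathbb E_t$ we have $\nu_0=\nu+tk\chi_*$. So Proposition 6 gives
$$\mathbb E_t\,\nu_0(U^\tau)=\frac\theta\beta\big(\sigma(\log m_N)-k\big)-t\,\sigma(U^\tau)+O(s^{-1/16}).$$

Finally, sum (7.4) over the $w_a$ and integrate against τ, omitting self-interactions. This gives
$$-F(\tau)-\tfrac12\sigma(U^\tau)=-\sum_{a<b}G(w_a,w_b)-\tfrac12\sum_a\log\operatorname{rad}(w_a).$$
Insert the last two displays in (7.5). ∎

## 8. The chemical potential

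**Proposition 8.** For each fixed $j$, the increment $\mathsf D_j=\Lambda_{j+1}-\Lambda_j$ converges as $N\to\infty$. The limit $\mathsf D$ is finite and depends only on β.

*Proof.* **Step 1: asymptotic convexity.** We show that, for each fixed $j$,
$$\liminf_{N\to\infty}(\mathsf D_{j-1}-\mathsf D_{j-2})\ge0.\tag{8.1}$$
In the gas with background $\mu^j$, let $M$ count the particles in $\{s\le d\le s+2\}$, where $s$ is large and fixed. Proposition 7 and $G\ge0$ give
$$1-\frac1{\mathbb EM}\le\frac{\mathbb EM(M-1)}{(\mathbb EM)^2}\le\exp\big(\mathsf D_{j-1}-\mathsf D_{j-2}+Cs^{-1/16}\big).$$
So it suffices to show that $\mathbb EM\to\infty$.

Take $w$ with $d(w)=s+1$, and let $B=B(\hat w,r_0)$. By (3.4), $\mathbb P(X(B)\ge1)\ge3/4$ for a large constant $r_0$. By (3.2), Jensen's inequality and (3.1),
$$\mathbb EX(B(w,1))\ge c(s)\,\mathbb E\sum_{z_i\in B}e^{\beta(\bar U(w)-\bar U(z_i))}.$$
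Since $\Delta\bar U\ge-C$,
$$\sup_B\bar U-\bar U(w)\le C+C\int_{B(\hat w,r_0+1)}|\bar U-\bar U(w)|.$$
By (3.3), this is at most $C(s)$ with probability at least 3/4. Hence $\mathbb EX(B(w,1))\ge c'(s)>0$. The strip contains at least $cR$ disjoint such discs, which proves (8.1).

**Step 2: localizing extra charge.** Fix a large ℓ and put $J=\lfloor\ell^{7/4}\rfloor$. From now on $N\to\infty$ first, and constants do not depend on ℓ. For integers $|i|,|b|\le3J$ we claim that
$$\log Z(\mu^i+b\chi_\ell)=\Lambda_{i+b}-i\theta\chi_*(\log m_N)+O(J\ell^{-1/16}).\tag{8.2}$$

Let $\sigma=\chi_\ell-\chi_*$ and $\mu_t=\mu^{i+b}+t\sigma$, with density $m_t$, for $t$ between 0 and $b$. By Newton's theorem, $\psi=\nabla U^\sigma/(2\pi m_t)$ is supported inside Σ. It satisfies the hypotheses of Proposition 6 with $L(x)=\min(R,\ell+|x|)$. Hence
$$\frac d{dt}\log Z(\mu_t)=-\beta\,\mathbb E\nu(U^\sigma)=-\theta\,\sigma(\log m_t)+O(\ell^{-1/16}).$$
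Since $m_N(0)=1$, we have $\sigma(\log m_t)=-\chi_*(\log m_N)+O(\ell^{-1/4})$. Integrating in $t$ proves (8.2).

**Step 3: exchanging a disc.** Take two independent gases, built from $(Q_1,N_1)$ and $(Q_2,N_2)$, with $N_1,N_2\to\infty$ in any manner. Give them $\lambda=0$ and backgrounds
$$\mu_1^{2J}+J\chi_\ell\qquad\text{and}\qquad\mu_2^{-3J}.$$
Exchange their particles in the random disc $D_\ell=\ell D$, which contains the support of $\chi_\ell$. Put
$$\eta=\nu_2-\nu_1,\qquad e=1_{D_\ell}(\mu_2^{-3J}-\mu_1^{2J}),\qquad b=\eta(D_\ell)+e(\mathbb C).$$
The density of $e$ is $o(1)$. The number $b$ is an integer, and the new configurations are neutral with respect to the backgrounds
$$\mu_1^{2J}+b\chi_\ell\qquad\text{and}\qquad\mu_2^{-3J}+(J-b)\chi_\ell.$$
Their fluctuation measures are $\nu_1+\alpha+e'$ and $\nu_2-\alpha-e'$, where
$$\alpha=1_{D_\ell}\eta-\eta(D_\ell)\chi_\ell,\qquad e'=e-e(\mathbb C)\chi_\ell.$$

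Both confining potentials vanish on $D_\ell$. By (4.5), the total change $\mathcal E$ of energy therefore differs by $o(1)$ in $L^2$ from $\mathcal E_0=-[\alpha,\eta-\alpha]$. Since $\eta(\mathbb C)=0$,
$$\mathcal E_0=-\iint_{x\in D_\ell,\ y\notin D_\ell}\Gamma(x/\ell,y/\ell)\,d\eta(x)\,d\eta(y),\qquad\Gamma(x,y)=[\delta_x-\chi,\delta_y-\chi].$$
We prove three estimates, in which expectations include $D$:
$$|\mathbb E\mathcal E_0|\lesssim\ell^{3/2},\qquad\|\mathcal E_0\|_2\lesssim\ell^5,\qquad\mathbb P(|b|>J/2)\lesssim\ell^{-10}.\tag{8.3}$$

*First estimate.* Averaging over $D$ produces the kernel $P_1\Gamma$. We have
$$\Gamma(x,y)=\Gamma_\infty(x)+U^\chi(y)-\log|x-y|,\qquad\Gamma_\infty=U^\chi+[\chi,\chi].$$
By Lemma 4, the kernel
$$P_1\Gamma-P_0(x)\Gamma_\infty(x)\big(1-\Xi(x-y)\big)$$
is negligible, so it contributes $O(\ell^{3/2})$. The subtracted term vanishes on the diagonal, so we may include the diagonal when integrating it. Its part $P_0(x)\Gamma_\infty(x)$ integrates to zero, since $\eta(\mathbb C)=0$. Its other part contributes $O(\log^2\ell)$ by (4.1).

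*Second estimate.* Split $\eta-\alpha$ using $\Xi_{10\ell}$. The near part of $[\alpha,\eta-\alpha]$ is $O(\ell^4\log\ell)$ in $L^2$, because the correlation functions are bounded (Lemma 1). Up to sign, the far part is $\int_{D_\ell}W\,d\eta$, where
$$W(x)=\eta\big((1-\Xi_{10\ell})U^{\delta_x-\chi_\ell}\big).$$
This function is harmonic in $B(0,5\ell)$. So (4.4) and the mean value property give $\|\sup_{D_\ell}|W|\|_4\lesssim\log\ell$. The far part is thus $O(\ell^2\log\ell)$ in $L^2$.

*Third estimate.* Smooth $1_{D_\ell}$ across a ring of width $\ell^{1/2}$. Then (3.4) and Lemma 1 give $\|b\|_p\lesssim\ell^{3/2}$. Apply Markov's inequality with $p=40$.

Let $\mathcal A=\{|b|\le J/2\}$. By (8.3), $\mathbb E[\mathcal E\mid\mathcal A]\le C\ell^{3/2}$. For fixed $D$, the exchange is an involution on pairs of finite configurations. It preserves the product of the reference measures $\sum_ndz_1\cdots dz_n/n!$. Changing variables and applying Jensen's inequality,
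$$\sum_{|b|\le J/2}\frac{Z_1(\mu_1^{2J}+b\chi_\ell)\,Z_2(\mu_2^{-3J}+(J-b)\chi_\ell)}{Z_1(\mu_1^{2J}+J\chi_\ell)\,Z_2(\mu_2^{-3J})}\ge\mathbb E\big[1_{\mathcal A}e^{-\beta\mathcal E}\big]\ge e^{-C\ell^{3/2}}.$$
Take the largest term and apply (8.2). For some $|b|\le J/2$,
$$\Lambda^{(2)}_{-2J-b}-\Lambda^{(2)}_{-3J}\ge\Lambda^{(1)}_{3J}-\Lambda^{(1)}_{2J+b}-CJ\ell^{-1/16}.$$

Each difference is a sum of $J-b\ge J/2$ increments. Those on the left have indices below $-J$, and those on the right have indices above $J$. So (8.1) gives, for fixed $j_1,j_2$ and large ℓ,
$$\limsup_{N_1,N_2\to\infty}\big(\mathsf D^{(1)}_{j_1}-\mathsf D^{(2)}_{j_2}\big)\le C\ell^{-1/16}.$$
Let $\ell\to\infty$, and then exchange the roles of the two gases. We obtain $\mathsf D^{(1)}_{j_1}-\mathsf D^{(2)}_{j_2}\to0$. The Cauchy criterion gives convergence to a finite limit, independent of $j$ and $Q$. ∎

**Proof of Theorem 1.** Apply Propositions 7 and 8 with $j=0$, and undo the dilation. This gives the theorem with $e^{f_\beta}$ replaced by $C_\beta=e^{-\mathsf D-\theta}\pi^{-\theta}$, which is independent of $Q$.

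To identify $C_\beta$, take $Q=|z|^2$. Then $q=1$, $\operatorname{rad}(w)=|w|^2-1$, and $\zeta_Q(w)=\frac12(|w|^2-1)-\log|w|$ outside the unit disc. For fixed $N$, dominated convergence gives
$$\rho_1(w)\sim N\frac{Z_{N-1}}{Z_N}e^{-\beta N|w|^2/2}\big(\sqrt N|w|\big)^{\beta(N-1)}\qquad(w\to\infty).$$
Our asymptotic formula is uniform in $w$, so comparison yields
$$Z_{N-1}/Z_N=(C_\beta+o(1))\,N^{\beta/4}(e/N)^{\beta N/2}.$$
Summing logarithms over $N$ shows that $f_\beta$ exists and equals $\log C_\beta$. ∎

## 9. Extreme particles

We return to the original scale, and write $d=\operatorname{dist}(\cdot,S)$. We have $\operatorname{rad}\ge d$ everywhere off $S$. Near $S$,
$$\operatorname{rad}(w)=2d\,(1+O(d)),\qquad e^{\omega_w(\log q)}=q(\hat w)(1+O(d)),\qquad\zeta_Q(w)=q(\hat w)d^2+O(d^3).\tag{9.1}$$
By (2.2), the integral of $I_N$ over $\{d\ge N^{-2/5}\}$ tends to zero.

**Proof of Theorem 2.** Let $M$ be the number of particles in $E_N$. Theorem 1 and $G\ge0$ give
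$$\mathbb EM=(1+o(1))\int_{E_N}I_N,\qquad\mathbb EM(M-1)\le(1+o(1))(\mathbb EM)^2.$$
When Λ = 0, the last assertion follows from
$$\mathbb EM-\tfrac12\mathbb EM(M-1)\le\mathbb P(M\ge1)\le\mathbb EM.$$

For the Poisson limit, fix $\varepsilon>0$ and $w\in E_N$. The set $\{G(\cdot,w)>\varepsilon\}$ is a hyperbolic disc about $w$, of radius depending only on ε.

If $d(w)\le c(\varepsilon)$, this set has diameter $O(d(w))$, and $d\asymp d(w)$ on it. Its $I_N$-mass is then $O(s^{2-\beta/2}e^{-cs^2})$, where $s=\sqrt N\,d(w)\to\infty$. Otherwise the set stays a fixed distance from $S$. In both cases its $I_N$-mass tends to zero, uniformly in $w$.

Since ε is arbitrary, the factors $e^{-\beta G}\le1$ can be dropped when Theorem 1 is integrated over $E_N^k$. So the $k$-th factorial moment of $M$ tends to $\Lambda^k$. The same argument gives the joint factorial moments for disjoint sets. ∎

**Proof of Theorem 3.** Use the coordinates $\hat w\in\partial S$ and $h=\beta Nq(\hat w)d^2$. By (9.1), uniformly for $d\le N^{-2/5}$,
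$$I_N(w)\,dw=(1+o(1))\,c_\beta\sqrt{Nq(\hat w)}\;h^{-(2+\beta)/4}e^{-h}\,|d\hat w|\,dh.\tag{9.2}$$
Put $h=a_N+x$. The measure converges to $c_\beta\sqrt q\,|d\hat w|\,e^{-x}dx$, with an integrable majorant on each half-line $x\ge x_0$. Theorem 2 gives (a). Part (b) follows by taking the probability that no point above level $x$ lies over the given circle.

For (c), put $A=\beta Nq(z_*)$, and define $y>0$ by $Ay^2=h_0:=b_N+x$. Let
$$E_N=\{\operatorname{Re}z>\operatorname{Re}z_*+y\}.$$
Outside a fixed neighbourhood of $z_*$, this set stays a positive distance from $S$ and contributes $o(1)$. Near $z_*$, parametrize ∂S by arclength $t$. Then $E_N$ is given by
$$d>y+\kappa t^2/2+O(|t|^3+yt^2).$$

On the scale $t\asymp(Ay)^{-1/2}\asymp(N\log N)^{-1/4}$, the corresponding lower limit for $h$ is $h_0+A\kappa yt^2+o(1)$. Throughout the neighbourhood it is at least
$$h_0+2cAyt^2-Ch_0|t|\ge h_0+cAyt^2-o(1).$$
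So (9.2) and dominated convergence give
$$\int_{E_N}I_N=(1+o(1))\,c_\beta\sqrt{Nq(z_*)}\;h_0^{-(2+\beta)/4}e^{-h_0}\sqrt{\frac\pi{\kappa Ay}}+o(1).$$
Since $Ay=\sqrt{Ah_0}$, the right side tends to $e^{-x}$ by the definition of $b_N$. Theorem 2 completes the proof. ∎

## References

[A] Y. Ameur, *A localization theorem for the planar Coulomb gas in an external field*, arXiv:1907.00923.

[AC] Y. Ameur, J. Cronvall, *Szegő type asymptotics for the reproducing kernel in spaces of full-plane weighted polynomials*, arXiv:2107.11148.

[AHM] Y. Ameur, H. Hedenmalm, N. Makarov, *Random normal matrices and Ward identities*, Ann. Probab. 43 (2015).

[AS] S. Armstrong, S. Serfaty, *Local laws and rigidity for Coulomb gases at any temperature*, Ann. Probab. 49 (2021).

[B] M. Bender, *Edge scaling limits for a family of non-Hermitian random matrix ensembles*, Probab. Theory Related Fields 147 (2010).

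[BBNY] R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, *The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem*, Adv. Theor. Math. Phys. 23 (2019).

[CESX] G. Cipolloni, L. Erdős, D. Schröder, Y. Xu, *Directional extremal statistics for Ginibre eigenvalues*, arXiv:2206.04443.

[CF] D. Chafaï, G. Ferré, *Simulating Coulomb and log-gases with hybrid Monte Carlo algorithms*, J. Stat. Phys. 174 (2019).

[CFTW] T. Can, P. J. Forrester, G. Téllez, P. Wiegmann, *Exact and asymptotic features of the edge density profile for the one component plasma in two dimensions*, arXiv:1310.3130.

[CP] D. Chafaï, S. Péché, *A note on the second order universality at the edge of Coulomb gases on the plane*, arXiv:1310.0727.

[HW] H. Hedenmalm, A. Wennman, *Planar orthogonal polynomials and boundary universality in the random normal matrix model*, Acta Math. 227 (2021).

[LS] T. Leblé, S. Serfaty, *Fluctuations of two dimensional Coulomb gases*, Geom. Funct. Anal. 28 (2018).

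[MM] Y. Ma, X. Meng, *Precise universal edge asymptotics for planar β = 2 Coulomb gases with radial external fields*, arXiv:2608.27880.

[R] B. Rider, *A limit theorem at the edge of a non-Hermitian random matrix ensemble*, J. Phys. A 36 (2003).

[T] E. Thoma, *A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits*, arXiv:2501.02733.
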